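\documentclass[a4paper,10pt,DIV=13]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,lmodern,parskip,enumitem,hyperref}
\setlist{nosep}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\DD}{\mathfrak{D}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\La}{\Lambda}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\Pp}{\mathsf{P}}
\newcommand{\GG}{\mathcal{G}_\beta}
\newcommand{\Gin}{\mathsf{Gin}}
\newcommand{\Fluct}{\mathrm{Fluct}}
\newcommand{\Diff}{\mathsf{Diff}}
\newcommand{\Rem}{\mathrm{Rem}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\Sf}{\mathsf{S}}
\newcommand{\bu}{\bar u}
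\newcommand{\ind}{\mathbf{1}}
\newcommand{\Lloc}{L^1_{\mathrm{loc}}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Id}{Id}

\begin{document}
\title{\LARGE DLR equations for the 2DOCP without a priori bounds: every infinite solution is translation-invariant and number-rigid}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Dobrushin-Lanford-Ruelle (DLR) equations of the two-dimensional one-component plasma (2DOCP) at every positive temperature, assuming no estimate on the solutions. Every solution with infinitely many points is translation-invariant and number-rigid, has unit intensity, and obeys local laws and a central limit theorem with constants that depend only on the temperature. For radial cut-offs, the only other extremal solutions are the finite $\beta$-Ginibre ensembles.

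We also extend Lebl\'e's theorem, that bulk limit points of the 2DOCP solve these equations, to containers of arbitrary shape and to general confining potentials. It suffices that the distance to the boundary tends to infinity.

The proofs rest on an exact identity for the move of one particle and on the minimum principle.
\end{abstract}

\section{Introduction}
Fix $\beta>0$. We view a point configuration $\bX$ both as a locally finite set and as a sum of Dirac masses, and write $\bX_\La$ for its restriction to $\La$. For a bounded Borel set $\La\subset\R^2$, let
\[
\mathsf F_\La(\bX):=\frac12\iint_{\La\times\La,\ x\ne y}-\log|x-y|\,d(\bX-\Leb)(x)\,d(\bX-\Leb)(y).
\]
The 2DOCP in a container $\Omega_N$ of area $N$ is the law of $N$ points in $\Omega_N$ with density proportional to $e^{-\beta\mathsf F_{\Omega_N}}$.

Lebl\'e \cite{Leb24} considers the case where $\Omega_N$ is a disk, seen from a point at distance of order $\sqrt N$ from the boundary. He proves that the limit points as $N\to\infty$ solve a system of DLR equations and are number-rigid. He also proves translation-invariance for the solutions that are \emph{good}. Goodness is a list of bounds on the intensity and on exponential moments of point counts, of linear statistics and of the energy cost of localized translations. For limit points these bounds come from the finite-volume theory. We show here that the equations alone suffice.

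\subsubsection*{The DLR equations.}
Let $\DD(a,r)$ be the open disk of center $a$ and radius $r$, and $\DD(r):=\DD(0,r)$. As in \cite{Leb24}, fix a smooth non-negative partition of unity $\chi=(\chi_i)_{i\ge0}$, with $\chi_0$ supported in $\DD(2)$, $\chi_i$ supported in $\DD(2^{i+1})\setminus\DD(2^{i-1})$ for $i\ge1$, and $|\nabla^k\chi_i|\le C2^{-ik}$ for $k\le3$. Set $\theta_p:=\sum_{i\le p}\chi_i$. If $\bX'$ is a configuration in $\La$ with $\bX(\La)$ points, the \emph{move function} is
\begin{equation}\label{move}
\mathsf M_\La(\bX',\bX):=\lim_{p\to\infty}\iint_{\La\times\La^c}-\log|x-y|\,d(\bX'-\bX_\La)(x)\,\theta_p(y)\,d(\bX-\Leb)(y).
\end{equation}
A point process $\Pp$ is a \emph{solution of the DLR equations} if, for every bounded Borel set $\La$, the limit \eqref{move} exists almost surely, uniformly in $\bX'$, and
\begin{equation}\tag{DLR}\label{DLR}
\Pp\big(\bX_\La\in d\bX'\ \big|\ \bX_{\La^c},\ \bX(\La)=n\big)\ \propto\ e^{-\beta(\mathsf F_\La(\bX')+\mathsf M_\La(\bX',\bX))}\,\mathsf{Bin}_{\La,n}(d\bX').
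\end{equation}
Here $\mathsf{Bin}_{\La,n}$ is the law of $n$ independent uniform points in $\La$. Uniform convergence is the sense in which move functions are constructed in \cite[Sec.~6]{Leb24}.\footnote{It follows from pointwise convergence whenever $\bX(\DD(R))$ grows polynomially. Indeed, a Taylor expansion of $\log|x-y|$ in $x$ then leaves an absolutely convergent remainder and a polynomial in $x$ of bounded degree.}

\subsection{Main results}
\paragraph{All solutions of the DLR equations.}
Let $\GG$ be the set of solutions that almost surely have infinitely many points. Let $\Gin_N$ be the law of $N$ points in $\R^2$ with density proportional to $\prod_{i<j}|x_i-x_j|^\beta\prod_ie^{-\beta\pi|x_i|^2/2}$. A process is \emph{number-rigid} if, for every bounded Borel set $\La$, $\bX(\La)$ is almost surely a function of $\bX_{\La^c}$.

\begin{theorem}\label{theo:all}
Let $\beta>0$.
\begin{enumerate}
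\item Every $\Pp\in\GG$ is translation-invariant, has intensity $1$, and is number-rigid.
\item The set $\GG$ is non-empty, convex and weakly compact, and it does not depend on $\chi$.
\item If $\chi$ is radial, the solutions of \eqref{DLR} are exactly the mixtures of an element of $\GG$ and of the laws $\Gin_N$, $N\ge0$.
\end{enumerate}
\end{theorem}
By item 3, the assumption of infinitely many points cannot be removed from item 1.

\paragraph{Limit points in arbitrary geometry.}
Fix $A\ge1$ and write $\log*\mu:=\int\log|\cdot-y|\,d\mu(y)$. A \emph{finite plasma} is given by two measurable functions $m,\omega$ with $0\le m\le A\omega$ and $\omega\le1$, where the background $m$ has compact support and integer mass $N\ge1$. It is the law of $N$ points with density proportional to
\begin{equation}\label{finite}
\prod_{i<j}|x_i-x_j|^\beta\prod_ie^{-\beta(\log*m)(x_i)}\,\omega(x_i),
\end{equation}
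which we assume to be integrable.

\begin{theorem}\label{theo:limit}
Let $(m_N,\omega_N)$ be finite plasmas with the same $\beta$ and $A$. Assume that on every bounded set, $m_N\to1$ uniformly and $\omega_N=1$ for $N$ large. Then their laws are tight, and every limit point belongs to $\GG$. Along a convergent subsequence, the law of $\bX_\La$ converges in total variation for every bounded Borel set $\La$.
\end{theorem}

There are two main examples.
\begin{itemize}
\item \emph{Hard walls.} Take $m_N=\omega_N=\ind_{\Omega_N-\mathsf x(N)}$, where $\Omega_N$ is \emph{any} bounded Borel set of area $N$. The assumption becomes $\dist(\mathsf x(N),\Omega_N^c)\to\infty$. For disks this condition is also necessary: if it fails, some limit point leaves a half-plane empty.
\item \emph{Soft confinement.} Consider the Coulomb gas in the external potential $NV(\cdot/\sqrt N)$, with $V$ continuous. Assume that the equilibrium measure has compact support and a bounded density $\mu_V$. The effective potential $\zeta=V-\log*\mu_V-\text{const}$ is non-negative and vanishes on that support. Take $m_N(x)=\mu_V(y)$ and $\omega_N(x)=e^{-\beta N\zeta(y)}$, with $y=(\mathsf x(N)+x)/\sqrt N$. No regularity or connectedness of the droplet is needed.
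\end{itemize}

\paragraph{Local laws and fluctuations.}
A \emph{potential} is a function $u\in\Lloc(\R^2)$, taken modulo additive constants, such that $\Delta u=2\pi(\bX-\Leb)$ for some configuration $\bX$. (It is the opposite of an electric potential.) We set
\[
u^\La:=u-\log*\bX_\La,\qquad \sigma_p:=\theta_p\,(\bX-\Leb),\qquad r_p:=u-\log*\sigma_p .
\]
The function $r_p$ is harmonic in $\DD(2^p)$. We write $u=u_\bX$ if $\nabla r_p\to0$ locally uniformly. A given $\bX$ has at most one such potential. Fix a smooth radial probability density $\nu$ supported in $\DD(1/2)$, and let $\bu:=u*\nu$. Finally, let $\Fluct[\varphi]:=\int\varphi\,d(\bX-\Leb)$.

\begin{theorem}\label{theo:fluct}
Let $\Pp\in\GG$. Then $u=u_\bX$ exists almost surely, and the following holds.
\begin{enumerate}
\item There are constants $c,C>0$, depending only on $\beta$, such that for all $a,z\in\R^2$,
\[
\E\, e^{c\bX(\DD(a,1))}\le C,\qquad \E\, e^{c|\nabla\bu(a)|}\le C,\qquad \E\, e^{c|\bu(z)-\bu(a)|}\le(2+|z-a|)^C .
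\]
\item For $\varphi\in C_c^\infty(\R^2)$, $\Fluct[\varphi(\cdot/L)]$ converges in law as $L\to\infty$ to a centered Gaussian variable of variance $\frac1{2\pi\beta}\int|\nabla\varphi|^2$. Its variance converges to the same value.
\end{enumerate}
\end{theorem}

\paragraph{Other summation rules.}
The integral in \eqref{move} converges only conditionally, and another way of summing it could add a harmonic external field. The next definition allows any such field, possibly random.

\begin{definition}
A random potential $u$ is a \emph{Gibbs potential} if, for every bounded Borel set $\La$, conditionally on $n=\bX(\La)$ and on $u^\La$ (modulo constants), the points in $\La$ have density proportional to
\begin{equation}\label{gibbs}
\prod_{i<j}|x_i-x_j|^\beta\prod_ie^{\beta u^\La(x_i)}\qquad\text{on }\La^n .
\end{equation}
\end{definition}

\begin{theorem}\label{theo:density}
For every Gibbs potential, $\lim_{R\to\infty}\bX(\DD(R))/\pi R^2$ exists almost surely and belongs to $\{0,\frac12,1\}$. On the event that it equals $1$, we have $u=u_\bX$. If this event has positive probability, the conditional law of $\bX$ belongs to $\GG$.
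\end{theorem}
Thus a state of density larger than $\frac12$ sustains no external field. The value $\frac12$ is the density of a half-plane.

\subsection{Connection with the literature}
\paragraph{DLR equations for log-gases.}
The closest work is \cite{Leb24}. Its proofs use the local laws of Armstrong and Serfaty \cite{AS21}, which hold at distance at least $CN^{1/4}$ from the boundary, the fluctuation bounds of \cite{Ser23}, and a hyperuniformity theorem to handle the hard wall. We use none of these. The recent work of Boursier and Lebl\'e on the fluid phase \cite{BL26} is also phrased in terms of DLR states and good processes. We know of no earlier result, at general $\beta$, on solutions that are not assumed to satisfy a priori bounds. For the one-dimensional log-gas, DLR equations were obtained in \cite{DHLM21}; see \cite{Ass26,CL26} for uniqueness and the variational principle. Carrying the field along with the configuration is an old idea \cite{AM80}; see also \cite{Lew22}.

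\paragraph{Moving one particle.}
Lemma~\ref{lem:exchange} is a form of Ameur's identity for weighted Lagrange polynomials \cite{Ame18,Ame21,AR23}. Bounding point counts by averaging a particle over circles, and iterating, is the idea behind Thoma's isotropic averaging \cite{Tho24,Tho25}. Long-distance moves appear in \cite{Tho23}. For ground states, Lieb's argument applies the maximum principle to the potential felt by one particle; see \cite{RNS15}. The new step here is to combine these ideas with a logarithmic barrier. This yields \emph{two-sided} local laws whose proof does not see the boundary condition.

\paragraph{Symmetry and fluctuations.}
The use of two opposite, area-preserving localized translations is due to Fr\"ohlich-Pfister \cite{FP81} and Georgii \cite{Geo99}, and was adapted to the 2DOCP in \cite{Leb24}. We spread the translation over many scales, so that its cost tends to zero and no exponential moment is needed. For finite systems, the central limit theorem is proved in \cite{LS18,BBNY19,Ser23}. Our proof uses a Ward identity, as in \cite{AHM15,BBNY19}. Number-rigidity then follows from the criterion of Ghosh and Peres \cite{GP17}.

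\subsection{Open questions}
We do not determine the size of $\GG$, so the questions of uniqueness and of convergence along the full sequence \cite[Sec.~1.4]{Leb24} are not settled here. In view of crystallization at zero temperature \cite{MS26}, one may expect several elements for large $\beta$. Theorem~\ref{theo:all} shows that translations cannot be the broken symmetry. Also, we bypass the definition of good processes: we do not prove that every element of $\GG$ satisfies all the bounds in that definition.

\subsection{Plan of the paper}
\begin{itemize}
\item Section~\ref{sec:prelim} contains classical facts and the exchange identity.
\item Sections~\ref{sec:points} and~\ref{sec:LL} give point counts and local laws, in finite and infinite volume.
\item Section~\ref{sec:large} proves Theorem~\ref{theo:density}, and Section~\ref{sec:limit} proves Theorem~\ref{theo:limit}.
\item Section~\ref{sec:TI} proves translation-invariance.
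\item Section~\ref{sec:fluct} completes the proofs of Theorems~\ref{theo:all} and~\ref{theo:fluct}.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}
\subsection{Notation and classical facts}
We identify $\R^2$ with $\mathbb C$, and write $\ell(z):=\log(2+|z|)$ and $|\varphi|_k:=\sup|\nabla^k\varphi|$. Constants $c,C>0$ depend only on $\beta$, $A$ and the fixed cut-off functions, unless stated otherwise. We use the following facts.
\begin{itemize}
\item[(H)] \emph{Harnack's inequality.} If $g\ge0$ is smooth in $\DD(z,2)$, then $\sup_{\DD(z,1)}g\le C\big(g(z)+\sup_{\DD(z,2)}|\Delta g|\big)$.
\item[(D)] \emph{Domination principle} \cite[Thm.~II.3.2]{ST97}. Let $\mu,\mu'$ be finite, non-zero, positive measures with compact support. Assume that $\mu$ has a bounded density and that $\mu'(\R^2)\le\mu(\R^2)$. If $\log*(\mu'-\mu)\le t$ holds $\mu$-a.e., then it holds everywhere.
\item[(S)] \emph{Compactness} \cite[Thm.~4.1.9]{Hor}. Let $v_k$ be subharmonic on $\R^2$, locally uniformly bounded above, with $v_k(0)$ bounded. Then a subsequence converges in $\Lloc$ to a subharmonic function $v$, and along it $\limsup v_k(z_k)\le v(z)$ whenever $z_k\to z$.
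\item[(C)] \emph{Continuity principle} \cite[Thm.~3.1.3]{Ran95}. A subharmonic function is continuous if its restriction to the support of its Laplacian is finite and continuous.
\item[(O)] \emph{Global solutions of the obstacle problem} \cite{Caf98}, \cite[Chaps.~2, 3, 5]{PSU12}. Let $w\ge0$ be continuous on $\R^2$, with $w(0)=0$, $\Delta w\le2\pi$, and $\Delta w=2\pi$ in $\{w>0\}$. Then $w$ is $C^{1,1}$ and convex, $w\le C|z|^2$, and $\Delta w=2\pi\ind_{\{w>0\}}$. At each of its boundary points, the set $\{w=0\}$ has Lebesgue density $0$ or $\frac12$.
\end{itemize}

\subsection{DLR equations in terms of potentials}
The property \eqref{gibbs} for a set passes to its subsets by further conditioning. It is therefore enough to check it along a sequence of disks exhausting $\R^2$. It is preserved when one conditions on an event that is unaffected by moving finitely many points.

\begin{lemma}\label{lem:equiv}
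A point process that is almost surely non-empty solves \eqref{DLR} if and only if $u_\bX$ exists almost surely and is a Gibbs potential.
\end{lemma}
\begin{proof}
Let $u$ be any potential with configuration $\bX$; one exists by the Weierstrass product theorem. If $\La\subset\DD(2^p)$, the integral in \eqref{move} equals
\[
-\int\big(u^\La-r_p+\log*\ind_\La\big)\,d(\bX'-\bX_\La).
\]
Move a single point in a large disk. We see that \eqref{move} converges uniformly for all $\La$ exactly when $r_p-r_p(0)$ converges locally uniformly. The limit is then harmonic, and subtracting it from $u$ gives $u_\bX$. For $u=u_\bX$ and $\bX'=\sum\delta_{x_i}$,
\[
\mathsf F_\La(\bX')+\mathsf M_\La(\bX',\bX)=-\sum_{i<j}\log|x_i-x_j|-\sum_iu^\La(x_i)+\text{const}.
\]
Finally, $\bX_{\La^c}$ and $u^\La=\lim_p\log*\big(\theta_p(\bX_{\La^c}-\Leb)\big)$, taken modulo constants, determine each other.
\end{proof}

\subsection{The exchange identity}
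Sections~\ref{sec:points} and~\ref{sec:LL} treat two settings together.
\begin{itemize}
\item[\textbf{(F)}] $\bX$ is a finite plasma, and $u:=\log*(\bX-m)$. Note that $u\to0$ at infinity.
\item[\textbf{(G)}] $u$ is a Gibbs potential. We then set $m=\omega=A=1$.
\end{itemize}
In both cases $\Delta u=2\pi(\bX-m)$, and $\bX$ almost surely has no multiple point. For $x\in\bX$, let $u^x:=u-\log|\cdot-x|$. The mean of $u^x$ over the circle $|z-x|=s$ is at least
\begin{equation}\label{mean}
u^x(x)+\sum_{y\in\bX,\ y\ne x}\log_+\frac s{|y-x|}-\frac{\pi As^2}2 .
\end{equation}

\begin{lemma}\label{lem:exchange}
In both settings, for every measurable $f\ge0$,
\begin{equation}\label{exchange}
\E\sum_{x\in\bX}\int f(x,z)\,e^{\beta(u^x(z)-u^x(x))}\,\omega(z)\,dz=\E\sum_{z\in\bX}\int f(x,z)\,\omega(x)\,dx .
\end{equation}
In setting (G), this also holds under the conditional law \eqref{gibbs} if $f$ vanishes outside $\La\times\La$.
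\end{lemma}
\begin{proof}
Consider \eqref{finite} or \eqref{gibbs}. Given the other points, $x_1$ has density $Z^{-1}e^{\beta U}\omega$, where $U=u^{x_1}$ does not depend on $x_1$. On both sides of \eqref{exchange}, the term indexed by $x_1$ thus has conditional expectation
\[
Z^{-1}\iint f(x,z)\,e^{\beta U(z)}\,\omega(x)\omega(z)\,dx\,dz .
\]
Sum over the labels. In setting (G), let $\La$ increase to $\R^2$ and use monotone convergence.
\end{proof}

\section{Bounds on the number of points}\label{sec:points}
\begin{proposition}\label{prop:points}
In both settings, $\sup_{a\in\R^2}\E\,2^{\beta\bX(\DD(a,1))}\le C$.
\end{proposition}

\begin{proof}[Proof in setting (G)]
Let $D=\DD(a,r)$ with $r\le1$, and let $x\in\bX_D$. For $4r\le s\le5r$, the mean \eqref{mean} is at least $u^x(x)+(\bX(D)-1)\log2-40$. These circles fill an annulus of area $9\pi r^2$ inside $\DD(a,6r)$. Use Jensen's inequality and \eqref{exchange} with $f=\ind_D(x)\ind_{\DD(a,6r)}(z)$ to get
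\begin{equation}\label{growth}
\E\big[\bX(D)\,2^{\beta\bX(D)}\big]\le e^{41\beta}\,\E\,\bX(\DD(a,6r)).
\end{equation}

Now fix $a_0$, let $\La=\DD(a_0,13)$, and let $\E'$ be the expectation under the conditional law \eqref{gibbs}. Then \eqref{growth} holds for $\E'$ as long as $\DD(a,6r)\subset\La$. The disk $\DD(a,6r)$ is covered by a universal number $k_0$ of disks of radius $r/2$ with centers in it. Choose $t_0$ with $2^{\beta t_0}=2k_0e^{41\beta}$. The function $t\mapsto t2^{\beta t}$ is convex. Hence, if $t:=\E'\bX(D)\ge t_0$, one of the smaller disks has expected count at least $2t$.

Suppose that $\E'\bX(\DD(a_0,1))\ge t_0$, and iterate. We obtain disks of radius $2^{-j}$ with expected count at least $2^jt_0$. All the disks involved lie in $\DD(a_0,12)$, because $6\sum_j2^{-j}=12$. This is impossible, since $\bX(\La)$ is fixed under $\E'$. So $\E\bX(\DD(a_0,1))\le t_0$ for every $a_0$, and \eqref{growth} with $r=1$ concludes.
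\end{proof}

\begin{proof}[Proof in setting (F)]
Here the disk may touch a wall, so we use global neutrality instead. Let $S:=\sup_a\E\bX(\DD(a,1))\le N$. By translation we consider $a=0$, and we set $n:=\bX(\DD(1))$. Fix an integer $k$ with $\beta(k-1)\ge3$.

Assume that $n\ge k+2$. Let $x,y_1,\dots,y_k$ be distinct points of $\bX$ in $\DD(1)$, and let $\mathbf Y$ be the rest of $\bX$. Set
\[
U:=u^x-\sum_i\log|\cdot-y_i|=\log*(\mathbf Y-m).
\]
We have $U(x)\ge u^x(x)-k\log2$. Averaging $U$ over $|z-x|=4$ as in \eqref{mean}, we find $z_0$ with $|z_0|\le5$ and
\[
U(z_0)\ge u^x(x)+n\log2-C .
\]

Let $C_0:=\log2+\pi A/2$ and
\[
E:=\{z:\ U(z)+\log(1+|z-z_0|)>U(z_0)-C_0-1\}.
\]
We claim that $m':=m\ind_E$ has mass larger than $1$. Suppose not. Since $|z-y|\le(1+|z-z_0|)(1+|y-z_0|)$ and $\int\log(1+|y-z_0|^{-1})\,m'(y)\,dy\le C_0$, we have
\[
\log*m'(z)\le\log(1+|z-z_0|)+\log*m'(z_0)+C_0\qquad\text{for all }z.
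\]
So the function $U+\log*m'=\log*\big(\mathbf Y-(m-m')\big)$ is, outside $E$, at most its value at $z_0$ minus $1$. The mass of $m-m'$ is at least $N-1$, which exceeds that of $\mathbf Y$. By (D) the same bound holds at $z_0$, which is absurd.

Remove from $E$ the disks $\DD(y_i,\eta)$, where $k\pi\eta^2A=\frac12$. The remaining set has $m$-mass at least $\frac12$. On it we have $|z-y_i|\ge c(1+|z|)$, and therefore
\[
u^x(z)-u^x(x)\ge n\log2+(k-1)\log(1+|z|)-C .
\]
Since $\omega\ge m/A$, it follows that $\int(1+|z|)^{-3}e^{\beta(u^x(z)-u^x(x))}\omega(z)\,dz\ge c2^{\beta n}$.

Now \eqref{exchange} with $f=\ind_{\DD(1)}(x)(1+|z|)^{-3}$ gives $\E[n2^{\beta n}]\le C(1+S)$. The same holds for every center $a$. By Jensen's inequality $S2^{\beta S}\le C(1+S)$, so $S\le C$, and the result follows.
\end{proof}

\section{Local laws from the minimum principle}\label{sec:LL}
We first compare $\bu$ at a fixed location with its values at the particles. Recall that $\Delta\bu=2\pi(\bX-m)*\nu$.

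\begin{lemma}\label{lem:T}
There is $\kappa=\kappa(\beta,A)$ such that the following holds in both settings. If $\omega=1$ on $\DD(a,1)$, then
\begin{equation}\label{compare}
\E\sum_{x\in\bX}e^{\beta(\bu(a)-\bu(x))}\,(2+|x-a|)^{-3-\beta}\le C .
\end{equation}
Moreover, there is a random variable $T_a\ge0$ with $\E e^{cT_a}\le C$ such that, for all $x\in\bX$ and $z\in\R^2$,
\begin{equation}\label{Ta}
\bu(x)\ge\bu(a)-T_a-\kappa\ell(x-a),\qquad \bX(\DD(z,4))\le T_a+\kappa\ell(z-a).
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{mean}, $u^x(x)\le u^x*\nu(x)+C\le\bu(x)+C$. Also $u^x*\nu(a)\ge\bu(a)-\ell(x-a)$. Apply \eqref{exchange} with $f=(2+|x-a|)^{-3}\nu(z-a)$. Jensen's inequality in $z$ bounds the left-hand side from below, and Proposition~\ref{prop:points} bounds the right-hand side. This gives \eqref{compare}.

Let $Z_a$ be the sum in \eqref{compare} plus $\sum_{j\in\Z^2}(2+|j|)^{-3}e^{c\bX(\DD(a+j,5))}$. For $c$ small, Proposition~\ref{prop:points} and H\"older's inequality give $\E Z_a\le C$. Each term of these sums is at most $Z_a$, so $T_a:=C(1+\log_+Z_a)$ satisfies \eqref{Ta}.
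\end{proof}

In setting (G), we say that $u$ is \emph{neutral} if
\[
\liminf_{R\to\infty}R^{-2}\sup_{\DD(R)}|\bu|=0 .
\]
This event is unaffected by moving finitely many points. It implies $\bX\neq\emptyset$, since otherwise the mean of $\bu$ over $|z|=R$ is $-\pi R^2/2+\text{const}$.

\begin{proposition}\label{prop:min}
There is $\rho=\rho(\beta,A)\ge1$ with the following property. Call $a$ \emph{regular} if $\omega=1$ and $m\ge\frac12$ on $\DD(a,\rho)$. In setting (F), and in setting (G) on the event that $u$ is neutral, for every regular $a$ we have almost surely
\begin{equation}\label{lower}
\bu(z)\ge\bu(a)-C\big(T_a+\ell(z-a)\big)\qquad\text{for all }z\in\R^2 .
\end{equation}
\end{proposition}
\begin{proof}
Let $\kappa'>0$ be a constant, to be chosen below. Take $s\ge1$ such that $\nu_s:=s^{-2}\nu(\cdot/s)$ satisfies $\kappa'\nu_s\le\frac14$, and set $\rho:=s+1$. Define
\[
b:=\kappa'\,(\log*\nu_s)(\cdot-a),\qquad g:=\bu+b+\varepsilon|z|^2 ,
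\]
with $\varepsilon=0$ in setting (F) and $\varepsilon\in(0,1]$ in setting (G). The function $b-\kappa'\ell(\cdot-a)$ is bounded by a constant depending only on $\kappa'$ and $s$. Since $a$ is regular, the background absorbs the Laplacian of $b+\varepsilon|z|^2$:
\begin{equation}\label{lapg}
-2\pi A\le\Delta g\le2\pi\,\bX*\nu\qquad\text{on }\R^2 .
\end{equation}

In setting (F), $g\to+\infty$ at infinity, and we minimize $g$ over $\R^2$. In setting (G), take $R_k\to\infty$ as in the definition of neutrality, and minimize $g$ over the closure of $\DD(R_k)$. For $k$ large, the term $\varepsilon|z|^2$ forces the minimizers to lie in $\DD(R_k/2)$.

In both cases the minimizers form a non-empty compact set. Let $z_*$ be a point of its boundary. There is a point $x\in\bX$ in $\DD(z_*,1)$. Otherwise, by \eqref{lapg}, $g$ would be superharmonic near $z_*$, and hence constant near $z_*$.

Apply (H) to $g-g(z_*)$, using \eqref{lapg}. We get
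\[
g(x)\le g(z_*)+C_1\big(1+\bX(\DD(x,4))\big),
\]
where $C_1$ does not depend on $\kappa'$. Together with \eqref{Ta}, this yields
\[
g(z_*)\ge\bu(a)-(1+C_1)T_a-C_1+b(x)-(1+C_1)\kappa\,\ell(x-a).
\]
Choose $\kappa':=(1+C_1)\kappa$. Then $g\ge\bu(a)-(1+C_1)T_a-C$ on the whole domain of minimization, which is \eqref{lower} in setting (F). In setting (G), let $k\to\infty$ and then $\varepsilon\to0$.
\end{proof}

The difference $u-\bu$ is the convolution of $\bX-m$ with an integrable kernel supported in $\DD(1)$. Hence
\begin{equation}\label{uubar}
\int_{\DD(a,R)}|u-\bu|\le C\big(R^2+\bX(\DD(a,R+1))\big)\qquad(R\ge1).
\end{equation}

\begin{corollary}\label{cor:LL}
Consider setting (F), or setting (G) with $u$ almost surely neutral. If $a$ and $z$ are regular, then almost surely
\begin{equation}\label{twosided}
|\bu(z)-\bu(a)|\le C\big(T_a+T_z+\ell(z-a)\big).
\end{equation}
If $R\ge1$ and all points of $\DD(R)$ are regular, then
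\begin{equation}\label{L2}
\Big\|\int_{\DD(R)}|u-\bu(0)|\Big\|_{L^2(\Pp)}\le CR^2\ell(R).
\end{equation}
In setting (G), the variables
\[
W_a:=1+\bX(\DD(a,5))+\sup_{\DD(a,3)}\big|\nabla u^{\DD(a,5)}\big|
\]
satisfy $\sup_a\E e^{cW_a}\le C$.
\end{corollary}
\begin{proof}
To get \eqref{twosided}, use \eqref{lower} twice, exchanging $a$ and $z$. Then \eqref{L2} follows from \eqref{uubar} and Proposition~\ref{prop:points}.

The function $h:=u^{\DD(a,5)}+\frac\pi2|\cdot-a|^2$ is harmonic in $\DD(a,5)$, so $h=h*\nu$ on $\DD(a,4)$. Interior gradient estimates give
\[
W_a\le C\Big(1+\bX(\DD(a,5))+\int_{\DD(a,4)}|\bu-\bu(a)|\Big).
\]
We conclude with \eqref{twosided} and the inequalities of Jensen and H\"older.
\end{proof}

\section{Large-scale behavior: proof of Theorem~\ref{theo:density}}\label{sec:large}
In this section $u$ is a Gibbs potential, and we fix its additive constant by $\bu(0)=0$.

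\subsection{Almost sure bounds}
\begin{lemma}\label{lem:as}
Almost surely on $\{\bX\ne\emptyset\}$, there is a finite random constant $B$ such that, for all $z$,
\begin{equation}\label{as}
\bu(z)\le B\ell(z),\qquad\bX(\DD(z,4))\le B\ell(z),\qquad \bu(z)\ge-B\ell(z)\ \text{ if }\dist(z,\bX)<1 .
\end{equation}
If $u$ is neutral, then moreover $\int_{\DD(R)}|u|=O(R^2\log R)$.
\end{lemma}
\begin{proof}
The second bound, and the third one for $z\in\bX$, follow from \eqref{Ta} with $a=0$. Next, multiply \eqref{compare} by $(2+|a|)^{-3}$ and integrate in $a$. Keeping a single point $x\in\bX$, we find that almost surely
\[
\int e^{\beta\bu(a)}(2+|a|)^{-6-\beta}\,da<\infty .
\]
Since $\Delta\bu\ge-2\pi$, the value $\bu(z)$ exceeds the mean of $\bu$ over $\DD(z,1)$ by at most $\pi/4$. Jensen's inequality then gives the first bound. For the third bound, apply (H) on $\DD(x,2)$, $x\in\bX$, to the non-negative function $\sup_{\DD(x,2)}\bu-\bu$. The last claim follows from \eqref{as}, \eqref{lower} and \eqref{uubar}.
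\end{proof}

\begin{lemma}\label{lem:ident}
If a potential satisfies $\int_{\DD(R)}|u|=o(R^3)$, then $u=u_\bX$, for every choice of $\chi$.
\end{lemma}
\begin{proof}
We have $\Delta(\theta_pu)=2\pi\sigma_p+2\dive(u\nabla\theta_p)-u\Delta\theta_p$, and $\theta_pu$ has compact support. So, in $\DD(2^p)$,
\[
2\pi r_p=\log*\big(2\dive(u\nabla\theta_p)-u\Delta\theta_p\big).
\]
The derivatives of $\theta_p$ vanish in $\DD(2^p)$, and $|\theta_p|_k\le C2^{-pk}$. Hence, on $\DD(2^{p-1})$, we have $|\nabla r_p|\le C8^{-p}\int_{\DD(2^{p+1})}|u|\to0$.
\end{proof}

\subsection{Blow-downs}
We now argue deterministically, for a potential with $\bX\ne\emptyset$ that satisfies \eqref{as}. Set
\[
u_R:=R^{-2}u(R\,\cdot),\qquad\bu_R:=R^{-2}\bu(R\,\cdot),\qquad \bX^R:=R^{-2}\sum_{x\in\bX}\delta_{x/R}.
\]

\begin{lemma}\label{lem:blow}
Every sequence $R_k\to\infty$ has a subsequence along which $u_{R_k}\to-w$ in $\Lloc$, where $w$ is as in (O). Let $K:=\{w=0\}$, which is a closed convex set. Then:
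\begin{enumerate}
\item $\bX^{R_k}\to\ind_K\Leb$ vaguely.
\item If $x_k\in\bX$ and $x_k/R_k\to y$, then $y\in K$.
\item If $u$ is not neutral, then $0\in\partial K$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{as}, fact (S) applies to $\bu_{R_k}+\frac\pi2|z|^2$. Along a subsequence, $\bu_{R_k}\to-w$ in $\Lloc$, with $w\ge0$ and $w(0)=0$. By \eqref{uubar}, $u_{R_k}$ has the same limit. Hence $\bX^{R_k}$ converges vaguely to a measure $\mu$, and $\Delta w=2\pi(\Leb-\mu)$.

If $x_k\in\bX$ and $x_k/R_k\to y$, then $-w(y)\ge\limsup\bu_{R_k}(x_k/R_k)\ge0$ by (S) and \eqref{as}. This is item 2, and it shows that $w=0$ on $\supp\mu$. By (C), $w$ is continuous. So (O) applies and gives item 1.

For item 3, suppose that $w=0$ on $\DD(2\delta)$ for some $\delta\in(0,\frac12)$. The function $(-\bu-B\ell(R))_+$ is subharmonic in $\DD(R)$. Indeed, it vanishes where $\dist(\cdot,\bX)<1$, and $-\Delta\bu=2\pi$ where $\dist(\cdot,\bX)>\frac12$. The sub-mean value inequality gives
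\[
\sup_{\DD(\delta R_k)}(-\bu)\le B\ell(R_k)+C(\delta R_k)^{-2}\int_{\DD(2\delta R_k)}|\bu|=o(R_k^2).
\]
Together with the upper bound in \eqref{as}, this shows that $u$ is neutral.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:density}]
Let $d(R):=\bX(\DD(R))/\pi R^2$. We may assume that $\bX\ne\emptyset$.

\emph{Neutral case.} By Lemma~\ref{lem:as}, $u_R\to0$ in $\Lloc$, so $d(R)\to1$. By Lemma~\ref{lem:ident}, $u=u_\bX$. Conditioning on neutrality preserves the Gibbs property, so the conditional law belongs to $\GG$ by Lemma~\ref{lem:equiv}.

\emph{Non-neutral case.} Along any blow-down, $d(rR_k)\to d_K(r):=|K\cap\DD(r)|/\pi r^2$, locally uniformly in $r>0$. As $K$ is convex and $0\in\partial K$, the function $d_K$ is non-increasing and at most $\frac12$. If $d_K(1)=d_K(2)=t$, then $K\cap\DD(2)$ is a sector up to a null set. In that case $t$ is the density of $K$ at $0$, so $t\in\{0,\frac12\}$ by (O).

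Let $t\in(0,\frac12)$. For $R$ large, $d(R)\le t$ implies $d(2R)\le t$; otherwise some blow-down would have $d_K(1)=d_K(2)=t$. Since also $\limsup d\le\frac12$, the sequence $d(2^p)$ converges. Call its limit $t_*$. Every blow-down along powers of $2$ has $d_K=t_*$ on $[1,2]$. Hence $t_*\in\{0,\frac12\}$, and $d(R)\to t_*$.
\end{proof}
In particular, $u$ is almost surely neutral exactly when $\bX$ has density $1$.

\subsection{An infinite solution is neutral}
\begin{proposition}\label{prop:finite}
Almost surely, if $u=u_\bX$ and $u$ is not neutral, then $\bX$ is finite.
\end{proposition}
\begin{proof}
Suppose that $\bX$ is infinite. Pick points $x_k\in\bX$ tending to infinity, and $R_k=2^{p_k}$ with $R_k\le|x_k|<2R_k$. Extract a blow-down $w$. By Lemma~\ref{lem:blow}, $0\in\partial K$ and $K$ contains a point other than $0$.

After a further extraction, for each $j\ge0$ the functions $\theta_{p_k-j}(R_k\,\cdot)$ converge uniformly to some $\vartheta_j$, with $\ind_{\DD(2^{-j})}\le\vartheta_j\le\ind_{\DD(2^{1-j})}$. Up to additive constants, $R_k^{-2}r_{p_k-j}(R_k\,\cdot)$ then converges in the sense of distributions to $-H_j$, where
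\[
H_j:=w-\log*(\vartheta_j\ind_{K^c}).
\]
These functions are harmonic in $\DD(2^{-j})$, so their derivatives at $0$ converge too. Since $u=u_\bX$, both $\nabla r_p(0)$ and $\nabla^2r_p(0)$ tend to $0$. Therefore
\begin{equation}\label{Hj}
\nabla H_j(0)=0,\qquad\nabla^2H_j(0)=0 .
\end{equation}

\emph{Step 1: $K$ has empty interior.} Suppose not. By (O), $K$ has density $\frac12$ at $0$. So the sets $2^jK$ increase, up to a null set, to a half-plane. After a rotation this half-plane is $\Gamma=\{\Re y<0\}$. Since $\nabla w(0)=0$, the first equation in \eqref{Hj} gives, after rescaling,
\[
0=\int_{(2^jK)^c}\vartheta_j(2^{-j}y)\,\Re\frac1y\,dy\ \ge\ \int_{\DD(1)\setminus\Gamma}\Re\frac1y\,dy-\int_{(\DD(2)\cap\Gamma)\setminus2^jK}\frac{dy}{|y|}.
\]
The right-hand side tends to $2$ as $j\to\infty$, a contradiction.

\emph{Step 2: $K=\{0\}$.} By Step 1, $K$ is a null set, so $\Delta w=2\pi$ on $\R^2$. As $0\le w\le C|z|^2$, $w$ is a quadratic form. Let $e$ be a unit vector, and let $\phi$ denote the angle between $y$ and $e$. The second equation in \eqref{Hj}, with $j=0$, gives
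\[
\partial_e^2w=\pi-\int_{|y|>1}\vartheta_0(y)\frac{\cos2\phi}{|y|^2}\,dy\ \ge\ \pi-2\log2>0 .
\]
So $K=\{0\}$, which is a contradiction.
\end{proof}

Combining this with Lemma~\ref{lem:equiv} and Theorem~\ref{theo:density}, we obtain a description of $\GG$ that does not involve $\chi$.

\begin{corollary}\label{cor:G}
$\GG$ is the set of laws of the configurations of almost surely neutral Gibbs potentials. For such a potential, $u=u_\bX$ almost surely.
\end{corollary}

Item 1 of Theorem~\ref{theo:fluct} now follows from Corollary~\ref{cor:LL}, since $|\nabla\bu(a)|\le CW_a$.

\section{DLR equations for limit points: proof of Theorem~\ref{theo:limit}}\label{sec:limit}
Let $u_N:=\log*(\bX_N-m_N)$, shifted so that $\bu_N(0)=0$. For each $R$, all points of $\DD(R)$ are regular once $N$ is large. By \eqref{L2} and Proposition~\ref{prop:points}, the variables $\|u_N\|_{L^1(\DD(R))}$ and $|\Delta u_N|(\DD(R))$ are tight for every $R$. Sets on which these quantities are bounded for every $R$ are relatively compact in $\Lloc$. So $(u_N)$ is tight in $\Lloc$.

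Extract a convergent subsequence. By Skorokhod's theorem we may assume that $u_N\to u$ almost surely. Then $\bX_N$ converges vaguely to a configuration $\bX$, and $\Delta u=2\pi(\bX-\Leb)$. Every limit point of the laws of $\bX_N$ arises in this way.

\paragraph{The limit is a Gibbs potential.}
Let $\La=\DD(R)$, where $R$ is such that $\bX(\partial\La)=0$ almost surely. This excludes only countably many $R$. Almost surely, $\bX_N(\La)=\bX(\La)=:n$ for $N$ large, and the points in $\La$ converge. Thus $u_N^\La\to u^\La$ in $\Lloc$. In a neighborhood of $\overline\La$ we have $\Delta u_N^\La=-2\pi m_N\to-2\pi$ uniformly. Hence $u_N^\La\to u^\La$ uniformly on $\La$.

Let $\gamma_u$ denote the law \eqref{gibbs} on $\La^n$. We have shown that $\gamma_{u_N}\to\gamma_u$ in total variation, almost surely. For $f$ bounded and continuous on $\Lloc$ modulo constants, set
\[
f_\La(u):=\int f\Big(u^\La+\sum_i\log|\cdot-x_i|\Big)\,d\gamma_u(x_1,\dots,x_n).
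\]
Then $f_\La(u_N)\to f_\La(u)$ almost surely. Once $\omega_N=1$ on $\La$, \eqref{finite} gives $\E f(u_N)=\E f_\La(u_N)$. In the limit, $\E f(u)=\E f_\La(u)$.

So the law of $u$ is invariant under resampling the points in $\La$ according to $\gamma_u$. This resampling leaves $n$ and $u^\La$ unchanged, so $\gamma_u$ is the conditional law, and $u$ is a Gibbs potential. Averaging the convergence $\gamma_{u_N}\to\gamma_u$ also shows that the law of $(\bX_N)_\La$ converges in total variation.

\paragraph{The limit is neutral.}
By \eqref{L2} and Fatou's lemma, $\E\int_{\DD(R)}|u|\le CR^2\ell(R)$. By the Borel-Cantelli lemma, $u_R\to0$ in $\Lloc$ along $R=2^p$, almost surely. So $\bX$ has density $1$ along this sequence, and its law belongs to $\GG$ by Theorem~\ref{theo:density}. \qed

The same proof applies to a sequence of almost surely neutral Gibbs potentials. With Corollary~\ref{cor:G}, it shows that $\GG$ is weakly compact.

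\section{Translation-invariance}\label{sec:TI}
From now on $\Pp\in\GG$ and $u=u_\bX$, so Corollary~\ref{cor:LL} applies.

\subsection{The stress tensor}
We view vector fields as complex functions, and write $\partial,\bar\partial$ for the Wirtinger derivatives. Let $\xi:=2\partial u$ and $\xi^x:=2\partial u^x$, so that $\psi\cdot\nabla u=\Re(\psi\xi)$. For smooth compactly supported $g$ and $\psi$, define
\[
\TT[g]:=\mathrm{p.v.}\!\int\xi^2g,\qquad\Sf[\psi]:=\sum_{x\in\bX}\psi(x)\cdot\nabla u^x(x)-\int\psi\cdot\nabla u .
\]
The principal value is taken at each point of $\bX$.

\begin{lemma}\label{lem:stress}
We have
\begin{equation}\label{stress}
\Sf[\psi]=-\frac14\sum_{x\in\bX}\dive\psi(x)-\frac1{2\pi}\Re\TT[\bar\partial\psi].
\end{equation}
If $g$ and $\psi$ vanish outside $\DD(R)$, with $R\ge1$, then
\begin{equation}\label{stressbound}
\|\TT[g]\|_{L^2(\Pp)}\le CR^2(|g|_0+|g|_1),\qquad\|\Sf[\psi]\|_{L^2(\Pp)}\le CR^2(|\psi|_1+|\psi|_2).
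\end{equation}
\end{lemma}
\begin{proof}
Near $x\in\bX$ we have $\xi=(z-x)^{-1}+\xi^x$, where $\xi^x$ is smooth and $\bar\partial\xi^x=-\pi$. Recall that $\bar\partial z^{-1}=\pi\delta_0$ and $\mathrm{p.v.}\,z^{-2}=-\partial z^{-1}$. Expanding the square, we get
\[
\bar\partial(\mathrm{p.v.}\,\xi^2)=\sum_{x\in\bX}\big(-\pi\,\partial\delta_x+2\pi\xi^x(x)\,\delta_x\big)-2\pi\xi .
\]
Test against $\psi$ and take real parts. Since $\Re\partial\psi=\frac12\dive\psi$, this gives \eqref{stress}.

Now let $g$ be supported in $\DD(a,2)$. On that disk, $\xi$ is the sum of the terms $(z-x)^{-1}$, $x\in\bX_{\DD(a,5)}$, and of a function bounded by $W_a$. The function $G(x):=\int g(z)(z-x)^{-1}dz$ is $C|g|_1$-Lipschitz, and
\[
\int\frac{g(z)\,dz}{(z-x)(z-y)}=\frac{G(x)-G(y)}{x-y},\qquad\mathrm{p.v.}\!\int\frac{g(z)\,dz}{(z-x)^2}=\partial G(x).
\]
Hence $|\TT[g]|\le C(|g|_0+|g|_1)W_a^2$. A partition of unity at unit scale, Corollary~\ref{cor:LL} and \eqref{stress} give \eqref{stressbound}.
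\end{proof}

\subsection{A translation spread over many scales}
Fix a vector $e$ with $|e|\le1$. Let $v$ be a smooth divergence-free vector field, supported in $\DD(3)$ and equal to $e$ on $\DD(2)$. Let $\tau^t$ be its flow. Fix $L$ large. For $J\ge1$ and $1\le j\le J$, set
\[
\delta:=\Big(\sum_{i\le J}\frac1i\Big)^{-1},\qquad a_j:=\frac\delta j,\qquad L_j:=4^jL,\qquad \psi_j^\pm(x):=L_j\,\tau^{\pm a_j/L_j}(x/L_j)-x .
\]
The map $\Id+\psi_j^\pm$ is an area-preserving diffeomorphism. It is the identity outside $\DD(3L_j)$, and it is the translation by $\pm a_je$ on $\DD(L_j)$. Since $\tau^t=\Id+tv+O(t^2)$ in $C^2$,
\begin{equation}\label{psi}
|\psi_j^\pm|_k\le Ca_jL_j^{-k},\qquad|\psi_j^++\psi_j^-|_k\le Ca_j^2L_j^{-1-k}\qquad(k=0,1,2).
\end{equation}

Compose these maps, starting with the smallest scale. Each $\psi_{j+1}^\pm$ is constant on $\DD(3L_j)$, and the earlier maps preserve that disk and fix its complement. Therefore
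\[
\Phi^\pm:=(\Id+\psi_J^\pm)\circ\dots\circ(\Id+\psi_1^\pm)=\Id+\psi^\pm,\qquad\text{where }\psi^\pm:=\sum_j\psi_j^\pm .
\]
The maps $\Phi^\pm$ preserve area, and $\Phi^\pm(x)=x\pm e$ on $\DD(4L)$. For $L$ large, $|\psi^\pm|_1\le\frac12$.

\subsection{Effect on the energy}
Let $\La:=\DD(4L_J)$. For the points $x_i$ of $\bX$ in $\La$, set
\[
H:=-\sum_{i<j}\log|x_i-x_j|-\sum_iu^\La(x_i),\qquad\Diff:=H\circ\Phi^++H\circ\Phi^--2H .
\]
Here $\Phi^\pm$ acts on each point, and $u^\La$ is held fixed.

\begin{proposition}\label{prop:diff}
We have $\E|\Diff|\le C_L\,\delta$, where $C_L$ does not depend on $J$.
\end{proposition}
\begin{proof}
\emph{Step 1: a formula for $\Diff$.} Let $\mathcal E(\sigma):=-\frac12\iint_{x\ne y}\log|x-y|\,d\sigma\, d\sigma$. For $p$ large, write $\sigma_p=\bX_\La+\sigma'$. Then $\log*\sigma'=u^\La-r_p$, so
\[
H=\mathcal E(\sigma_p)-\mathcal E(\sigma')-\sum_ir_p(x_i).
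\]
The maps $\Phi^\pm$ preserve the measure $\sigma'$, and $\nabla r_p\to0$ on $\La$. Hence
\[
H\circ\Phi^\pm-H=-\frac12\lim_{p\to\infty}\iint_{x\ne y}\log|1+q^\pm|\,d\sigma_p\,d\sigma_p,\qquad q^\pm(x,y):=\frac{\psi^\pm(x)-\psi^\pm(y)}{x-y}.
\]
The quotient is taken in $\mathbb C$, and $|q^\pm|\le\frac12$. We split $\log|1+q|=\Re q+\Rem(q)$.

\emph{Step 2: the linear part.} By symmetry in $x$ and $y$, for any test field $\psi$,
\[
\frac12\Re\iint_{x\ne y}\frac{\psi(x)-\psi(y)}{x-y}\,d\sigma_p\,d\sigma_p=\Sf[\psi]-\int\psi\cdot\nabla r_p\,d\sigma_p\ \longrightarrow\ \Sf[\psi].
\]
So the linear part of $\Diff$ is $-\sum_j\Sf[\psi_j^++\psi_j^-]$. By \eqref{stressbound} and \eqref{psi}, its $L^1(\Pp)$ norm is at most $C\sum_ja_j^2\le C\delta^2$.

\emph{Step 3: bounds on the remainder.} Fix a sign and drop it from the notation. Let
\[
\alpha(x,y):=\sum_j\frac{a_j\,\ind\{\min(|x|,|y|)\le3L_j\}}{L_j+|x|}.
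\]
By \eqref{psi}, $|\nabla\psi(x)|+|q(x,y)|\le C\alpha(x,y)$. To check this for $\psi_j$, use its Lipschitz bound when $|x|\le6L_j$ and its uniform bound otherwise. The same estimate holds with $x$ and $y$ exchanged. It follows that
\[
|\nabla_xq|\le\frac{C\alpha(x,y)}{|x-y|},\qquad|\nabla_yq|\le\frac{C\alpha(y,x)}{|x-y|},\qquad|\nabla_x\nabla_yq|\le C\,\frac{\alpha(x,y)+\alpha(y,x)}{|x-y|^2}.
\]
The function $\Rem$ is smooth on $\{|q|\le\frac12\}$ and vanishes to second order at $0$. Also $|\nabla\theta_p|\le C/|x-y|$ when $x,y\in\supp\theta_p$. So the kernel $\mathcal K(x,y):=\Rem(q(x,y))\,\theta_p(x)\theta_p(y)$ satisfies, uniformly in $p$,
\begin{equation}\label{kernel}
|\mathcal K|+|x-y|\big(|\nabla_x\mathcal K|+|\nabla_y\mathcal K|\big)+|x-y|^2|\nabla_x\nabla_y\mathcal K|\le C\alpha(x,y)\,\alpha(y,x).
\end{equation}

\emph{Step 4: summation.} With a smooth cut-off in $x-y$, split $\mathcal K$ into a part supported in $\{|x-y|\le1\}$ and a part supported in $\{|x-y|\ge\frac12\}$. Bound the first part by counting points. For the second part, write $\bX-\Leb=\Delta u/2\pi$ and integrate by parts once in each variable.

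On the unit square centered at $z\in\Z^2$, both the mass of $\bX+\Leb$ and the integral of $|\nabla u|$ are at most $CW_z$. By \eqref{kernel}, for every $p$,
\[
\Big|\iint_{x\ne y}\Rem(q)\,d\sigma_p\,d\sigma_p\Big|\le C\sum_{i,j}a_ia_j\sum_{z,z'\in\Z^2}\frac{\ind\{\min(|z|,|z'|)\le4\lambda\}\ W_zW_{z'}}{(L_i+|z|)(L_j+|z'|)(1+|z-z'|)^2}.
\]
Here $\lambda:=\min(L_i,L_j)$, and we also set $\lambda':=\max(L_i,L_j)$.

We have $\E[W_zW_{z'}]\le C$, and by symmetry we may restrict the inner sum to $|z|\le|z'|$. Then $z$ takes $O(\lambda^2)$ values, and $(L_i+|z|)(L_j+|z'|)\ge\lambda(\lambda'+|z'|)$. For $|z|\le4\lambda$,
\[
\sum_{z'}\frac1{(\lambda'+|z'|)(1+|z-z'|)^2}\le\frac{C\log\lambda'}{\lambda'} .
\]
So the inner sum has expectation at most $C(\lambda/\lambda')\log\lambda'\le C_L4^{-|i-j|}\max(i,j)$. Finally,
\[
\sum_{i,j\le J}a_ia_j\,4^{-|i-j|}\max(i,j)=\delta^2\sum_{i,j\le J}\frac{4^{-|i-j|}}{\min(i,j)}\le C\delta .\qedhere
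\]
\end{proof}

\subsection{Conclusion}
Let $\gamma\propto e^{-\beta H}$ be the conditional law \eqref{gibbs} in $\La$, and let $\gamma^\pm$ be its image under $(\Phi^\pm)^{-1}$. Since $\Phi^\pm$ preserves $\La$ and area, $\gamma^\pm\propto e^{-\beta H\circ\Phi^\pm}$ with the same normalization. Given $n$ and $u^\La$, the functions $H\circ\Phi^\pm-H$ are bounded. The relative entropies therefore satisfy
\[
\mathrm{Ent}(\gamma\,|\,\gamma^+)+\mathrm{Ent}(\gamma\,|\,\gamma^-)=\beta\int\Diff\,d\gamma .
\]
Both are non-negative. By Pinsker's inequality, the total variation distance between $\gamma$ and its image under $\Phi^+$ is at most $(\beta\int\Diff\,d\gamma)^{1/2}$.

The configurations $\Phi^+(\bX)$ and $\bX+e$ coincide in $\DD(L)$. So for every event $\mathcal A$ depending only on the points in $\DD(L)$,
\[
|\Pp(\bX\in\mathcal A)-\Pp(\bX+e\in\mathcal A)|\le(\beta\,\E|\Diff|)^{1/2}\le(\beta C_L\delta)^{1/2}.
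\]
Let $J\to\infty$, so that $\delta\to0$. Since $L$ is arbitrarily large and $e$ is any vector with $|e|\le1$, $\Pp$ is translation-invariant. \qed

\section{Fluctuations and number-rigidity: proof of Theorems~\ref{theo:all} and~\ref{theo:fluct}}\label{sec:fluct}
For $g\in C_c^\infty$ we have $\Fluct[g(\cdot/L)]=\frac1{2\pi}\int(u-\bu(0))\,\Delta\big(g(\cdot/L)\big)$. By \eqref{L2}, this is $O(\log L)$ in $L^2(\Pp)$. Hence
\begin{equation}\label{LLN}
L^{-2}\sum_{x\in\bX}g(x/L)\longrightarrow\int g\qquad\text{in }L^2(\Pp).
\end{equation}
In particular, the stationary process $\Pp$ has intensity $1$.

\begin{lemma}\label{lem:ergodic}
If $g\in C_c^\infty$ has integral $0$ and $g_L:=L^{-2}g(\cdot/L)$, then $\TT[g_L]\to0$ in $L^2(\Pp)$.
\end{lemma}
\begin{proof}
By Lemmas~\ref{lem:as} and~\ref{lem:ident}, $u_{\bX-a}=u_\bX(\cdot+a)$. So the random field $Z(a):=\TT[\nu(\cdot-a)]$ is stationary. By \eqref{stressbound} it is square-integrable and continuous in mean square. Let $\varsigma$ be its spectral measure, which is finite. Then
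\[
\E\big|\TT[g_L*\nu]\big|^2=\E\Big|\int g_LZ\Big|^2=\int|\hat g(Lk)|^2\,d\varsigma(k)\longrightarrow0
\]
by dominated convergence, because $\hat g$ vanishes at $0$ and at infinity. Moreover, $g_L-g_L*\nu$ is $O(L^{-3})$ in $C^1$. By \eqref{stressbound}, $\TT[g_L-g_L*\nu]$ is $O(1/L)$ in $L^2(\Pp)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:fluct}]
Only item 2 remains. Let $\varphi_L:=\varphi(\cdot/L)$, $Y_L:=\Fluct[\varphi_L]$ and $\psi:=\nabla\varphi_L$. Take a disk $\La$ containing the support of $\varphi_L$. The density \eqref{gibbs} is locally in $W^{1,1}$, and its logarithmic derivative in $x_i$ is $\beta\nabla u^{x_i}(x_i)$. Let $f(y)=y$ or $f(y)=e^{ity}$. Integrating by parts in each $x_i$ gives
\[
\E\Big[f(Y_L)\sum_{x\in\bX}\big(\dive\psi(x)+\beta\,\psi(x)\cdot\nabla u^x(x)\big)\Big]+\E\Big[f'(Y_L)\sum_{x\in\bX}|\nabla\varphi_L(x)|^2\Big]=0 .
\]
All terms are integrable, by Proposition~\ref{prop:points} and Lemma~\ref{lem:stress}. Since $\int\psi\cdot\nabla u=-2\pi Y_L$, we have $\sum_x\psi(x)\cdot\nabla u^x(x)=\Sf[\psi]-2\pi Y_L$. With \eqref{stress}, we obtain
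\[
2\pi\beta\,\E[Y_Lf(Y_L)]=\E\Big[f'(Y_L)\sum_{x\in\bX}|\nabla\varphi_L(x)|^2\Big]+\E[f(Y_L)\,\mathsf{Err}_L],
\]
where
\[
\mathsf{Err}_L:=\Big(1-\frac\beta4\Big)\sum_{x\in\bX}\Delta\varphi_L(x)-\frac\beta{2\pi}\Re\TT[\bar\partial\psi].
\]
By \eqref{LLN} and Lemma~\ref{lem:ergodic}, $\sum_x|\nabla\varphi_L(x)|^2\to\int|\nabla\varphi|^2$ and $\mathsf{Err}_L\to0$ in $L^2(\Pp)$.

Set $s^2:=\frac1{2\pi\beta}\int|\nabla\varphi|^2$. The choice $f(y)=y$ gives $\E Y_L^2=s^2+o(1)(1+\|Y_L\|_{L^2})$, so $\E Y_L^2\to s^2$. Also $\E Y_L=0$, since the intensity is $1$. The choice $f(y)=e^{ity}$ shows that $h_L(t):=\E e^{itY_L}$ satisfies $h_L'(t)=-s^2t\,h_L(t)+o(1)$, locally uniformly in $t$. Hence $h_L(t)\to e^{-s^2t^2/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:all}]
\emph{Item 1.} Translation-invariance and unit intensity have been proved. For rigidity we follow \cite{GP17}. Let $\La$ be bounded and $\varepsilon>0$. In dimension two there is $\varphi\in C_c^\infty$ with $\varphi=1$ on $\DD(1)$ and $\int|\nabla\varphi|^2<2\pi\beta\varepsilon$. For $L$ large, $\varphi_L=1$ on $\La$, and $\E\,\Fluct[\varphi_L]^2\le\varepsilon$ by Theorem~\ref{theo:fluct}. Now
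\[
\bX(\La)=\int\varphi_L-\sum_{x\in\bX_{\La^c}}\varphi_L(x)+\Fluct[\varphi_L].
\]
So $\bX(\La)$ is a limit in $L^2(\Pp)$ of functions of $\bX_{\La^c}$, and hence is almost surely such a function.

\emph{Item 2.} Convexity is clear. Non-emptiness and compactness were proved in Section~\ref{sec:limit}. Independence of $\chi$ is Corollary~\ref{cor:G}.

\emph{Item 3.} The total number of points is unaffected by moves. So a solution is a mixture of an element of $\GG$ and of solutions with exactly $N$ points, $N\ge0$. Conversely, mixtures of solutions are solutions. The case $N=0$ is trivial.

If $\chi$ is radial, Newton's theorem gives $\log*\theta_p=\frac\pi2|z|^2+\text{const}$ on $\DD(2^p)$. Thus $u_\bX=\log*\bX-\frac\pi2|z|^2$ for every finite $\bX$, and $\Gin_N$ is a solution by Lemma~\ref{lem:equiv}. Now take any solution with $N\ge1$ points. By \eqref{gibbs}, it agrees with $\Gin_N$ once both are conditioned on all points lying in $\DD(R)$. Letting $R\to\infty$ shows that it equals $\Gin_N$.
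\end{proof}

\end{document}
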